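\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbN}{\mathbb N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\sS}{\mathsf S}
\newcommand{\gep}{\varepsilon}
\newcommand{\gD}{\Delta}
\newcommand{\gs}{\sigma}
\newcommand{\gl}{\lambda}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[Continuum limit and collective pinning]{Continuum limit of random twist maps \\ and collective pinning of an elastic line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An elastic line is pulled by a constant force through a centered random medium of strength $\gep$ (the quenched Edwards-Wilkinson model in dimension $1+1$). The collective pinning theory of Larkin and Ovchinnikov predicts that the force needed to set the line in motion is of order $\gep^{4/3}$. We prove this law in the sharp form $F_c(\gep)\sim\kappa\,\gep^{4/3}$, where $\kappa\in(0,\infty)$ depends on the medium only through its covariance. We also prove that for every $\gep>0$ there is a single threshold: the line is pinned below $F_c(\gep)$ and it is ballistic above. Both results rest on the identification of $F_c(\gep)$ with a growth rate for a composition of random area preserving maps. At weak disorder these maps are close to the identity, and we carry over to them the continuum limit that Comets, Giacomin and Greenblatt developed for Lyapunov exponents.

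\bigskip
\noindent\emph{AMS subject classification (2020 MSC)}: 60K37, 82C44, 37H15, 60F17
\end{abstract}

\maketitle

\section{Introduction}

Impurities can hold an elastic object in place against an applied force, even when each of them is very weak and they push forward as much as backward. The standard model of this phenomenon for a line is
\begin{equation}\label{eq:qew}
\dot u_i(t)\,=\,\nabla^2u_i(t)+\gep f_i(u_i(t))+F\,,\qquad u_i(0)=0\,,\qquad i\in\bbZ\,,
\end{equation}
where $\nabla^2u_i:=u_{i+1}+u_{i-1}-2u_i$, the $f_i$ are independent identically distributed (IID) centered random functions, $\gep>0$ is the strength of the disorder and $F$ is the applied force. One expects the line to be trapped if $F$ is below a critical value $F_c(\gep)$ and to slide otherwise.

The size of $F_c(\gep)$ for small $\gep$ is predicted by the theory of \emph{collective pinning} \cite{Larkin,LO}. If a segment of length $n$ is deformed by an amount of order one, the elastic force per site is about $n^{-2}$, while the random force per site is about $\gep n^{-1/2}$. The two match at the \emph{Larkin length} $n=\gep^{-2/3}$, and this suggests
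\begin{equation}\label{eq:LO}
F_c(\gep)\,\approx\,\gep^{4/3}\,.
\end{equation}
This estimate is a basic tool in several contexts.

\smallskip
\begin{itemize}
\item It gives the critical current for a vortex line in a superconductor with weak point defects, see the review \cite{Blatter}.
\item For a dislocation in a solid solution $\gep^2$ is proportional to the concentration $c$ of solute, and \eqref{eq:LO} is the $c^{2/3}$ hardening law of Labusch \cite{Labusch}.
\item With $f_i(u)=\sin(u-\theta_i)$ and uniform phases $\theta_i$, it gives the threshold field of a one dimensional charge density wave \cite{FL,LR}.
\end{itemize}
\smallskip

\noindent We refer to \cite{Wiese} for the physics of depinning and to \cite{DLR} for a numerical study of \eqref{eq:LO}.

The mathematical literature on \eqref{eq:qew} and its variants establishes that the two phases exist. Pinning at small force is proven in \cite{DDS} for obstacles that only oppose the motion, and in \cite{DJS} for certain media of zero mean. At large force, absence of stationary states is proven in \cite{CDL} and ballistic motion in \cite{DS12,DS17,BT}. The scaling of the critical force is determined in \cite{CDO} for a dislocation among sparse point obstacles, a regime which is not collective and has a different exponent. To the best of our knowledge two basic problems have remained open. The first is \eqref{eq:LO}, even as an order of magnitude. The second is whether pinning and ballistic motion are separated by a single value of the force. An intermediate phase does occur for suitably dependent obstacles \cite{DS17}, and Bodineau and Teixeira \cite{BT}, who give a finite size criterion for ballistic motion, ask whether their criterion holds all the way to the threshold.

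\medskip

We solve both problems for \eqref{eq:qew} with bounded smooth forces. The guiding idea comes from the work of Comets, Giacomin and Greenblatt \cite{CGG} on disordered Ising models. They consider products of random $2\times2$ matrices at distance $\sqrt\gD$ from the identity. They show that on the time scale $1/\gD$ the product becomes a diffusion, and that the Lyapunov exponent, divided by $\gD$, converges to the exponent of the diffusion. The critical force is not a Lyapunov exponent, but we will see that it is a growth rate for a composition of IID nonlinear maps of the plane. In the right variables these maps are at distance $\sqrt\gD$ from the identity, with $1/\gD$ equal to the Larkin length, and \eqref{eq:LO} becomes the statement that the growth rate passes to the continuum limit.

\subsection{The random maps and the depinning threshold}

Throughout, $\{f_i\}_{i\in\bbZ}$ are independent copies of a random $C^2$ function $f:\bbR\to\bbR$ such that:
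\smallskip
\begin{itemize}
\item[(H1)] $f(\cdot+a)$ has the same law as $f$ for every $a\in\bbR$, and $\bbE f(0)=0$;
\item[(H2)] $|f|\le1$ and $|f'|+|f''|\le C_f$, for a deterministic constant $C_f$;
\item[(H3)] $\gs^2:=\bbE[f'(0)^2]>0$.
\end{itemize}
\smallskip
We set $R(u):=\bbE[f(0)f(u)]$. No mixing in $u$ is required, so periodic forces are allowed, as well as derivatives of stationary potentials. The system \eqref{eq:qew} has a unique solution in $\ell^\infty(\bbZ)$, and $|u_i(t)|\le(\gep+|F|)t$.

In terms of the slopes $p_i=w_{i+1}-w_i$, the equilibrium equation $\nabla^2w_i+\gep f_i(w_i)=0$ reads
\begin{equation}\label{eq:map}
p_i\,=\,p_{i-1}-\gep f_i(w_i)\,,\qquad w_{i+1}\,=\,w_i+p_i\,.
\end{equation}
This is an iteration of IID area preserving twist maps. We call its solutions \emph{orbits}, and we write $p_n(a,s)$ for the slope at step $n$ of the orbit with $(w_1,p_0)=(a,s)$. For each fixed $(a,s)$ the slope is a centered random walk. But the orbits are all driven by the same medium, and exceptional ones do much better. Set
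\begin{equation}\label{eq:Sn}
S_n\,:=\,\max_{s\le0}\,p_n(0,s)\,.
\end{equation}

\begin{proposition}\label{th:rate}
For every $\gep>0$, almost surely
\begin{equation}\label{eq:Fc}
\lim_{n\to\infty}\frac{S_n}n\,=\,\sup_{n\ge1}\frac{\bbE S_n}n\,=:\,F_c(\gep)\in(0,\gep]\,.
\end{equation}
\end{proposition}

The notation is justified by our first main result.

\begin{theorem}\label{th:sharp}
For every $\gep>0$ there exists $c>0$ such that the following holds.
\begin{enumerate}
\item If $F<F_c(\gep)$ then $\sup_{t\ge0}u_0(t)<\infty$ almost surely.
\item If $F>F_c(\gep)$ then, almost surely,
\begin{equation}
\liminf_{t\to\infty}\frac{u_0(t)}t\,\ge\,c\,\min\big(F-F_c(\gep),1\big)^6\,.
\end{equation}
\end{enumerate}
\end{theorem}

\subsection{From the random maps to the diffusion model}

Set $\gD:=\gep^{2/3}$ and $P_i:=p_i/\gD$. Then \eqref{eq:map} becomes
\begin{equation}\label{eq:mapD}
P_i\,=\,P_{i-1}-\sqrt\gD\,f_i(w_i)\,,\qquad w_{i+1}\,=\,w_i+\gD P_i\,.
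\end{equation}
To write its continuum limit, expand $f(u)$ in an orthonormal basis of the closed span of $\{f(u)\}_{u\in\bbR}$ in $L^2(\bbP)$, and call $\phi(u)=(\phi_k(u))_k\in\ell^2$ the coefficients. Then $\langle\phi(u),\phi(v)\rangle=R(u-v)$, and $\phi$ is bounded, with a bounded Lipschitz derivative. Given independent standard Brownian motions $B_k$, consider the It\^o system
\begin{equation}\label{eq:sde}
\dd W(x)\,=\,\cP(x)\dd x\,,\qquad \dd\cP(x)\,=\,-\sum_k\phi_k(W(x))\dd B_k(x)\,.
\end{equation}
It generates a flow of $C^1$ diffeomorphisms of $\bbR^2$ \cite[\S~4.6]{Kunita}, whose law depends only on $R$. We write $\cP(x;s)$ for the second component of the solution that starts from $(0,s)$, and $\cS_L:=\sup_{s\le0}\cP(L;s)$ for $L\in\bbN$.

\begin{theorem}\label{th:LO}
The variables $\cS_L$ are integrable, the limit $\kappa:=\lim_{L\to\infty}\bbE\cS_L/L$ exists and is finite, and
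\begin{equation}\label{eq:main}
\lim_{\gep\searrow0}\frac{F_c(\gep)}{\gep^{4/3}}\,=\,\kappa\,.
\end{equation}
Moreover $\kappa\ge\bbE\cS_L/L$ for every $L$, and $\kappa-\bbE\cS_L/L=O(\sqrt{\log L/L})$.
\end{theorem}

\subsection{The tangent matrices and the constant $\kappa$}

To obtain \eqref{eq:LO} we still have to show that $\kappa>0$. The derivative of \eqref{eq:mapD} along an orbit is a product of IID matrices close to the identity, see \eqref{eq:M}. Its continuum limit is the linear system
\begin{equation}\label{eq:lin}
\dd Y(x)\,=\,J(x)\dd x\,,\qquad\dd J(x)\,=\,-\gs Y(x)\dd B(x)\,,\qquad(Y(0),J(0))=(0,1)\,,
\end{equation}
with $B$ a standard Brownian motion. This is the Schr\"odinger equation with white noise potential \cite{Halperin} at zero energy. Let
\[
\cL_1\,:=\,\limsup_{L\to\infty}\frac1L\log\bbE|J(L)|
\]
be its generalized Lyapunov exponent of order one.

\begin{proposition}\label{th:kappa}
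We have
\begin{equation}\label{eq:kappa}
0\,<\,\kappa\,\le\,\sqrt{2R(0)\cL_1}\,\le\,2^{1/6}R(0)^{1/2}\gs^{1/3}\,.
\end{equation}
\end{proposition}

For example, for the charge density wave $R(u)=\frac12\cos u$ and $0<\kappa\le1/\sqrt2$. The bound in terms of $\cL_1$ is the counterpart of the one that Fyodorov, Le Doussal, Rosso and Texier \cite{FLRT} derived for Gaussian potentials by counting equilibria with the Kac-Rice formula.

\begin{rem}
Rescaling $u$ in \eqref{eq:qew} shows that $\kappa$ is multiplied by $a^{2/3}r^{-1/3}$ when $R$ is replaced by $aR(\cdot/r)$. This is the dependence on the variance and on the range of the forces that is predicted by collective pinning theory. We have no closed formula for $\kappa$. We also make no claim about $F=F_c(\gep)$ or about interfaces of higher dimension, and the exponent $6$ in Theorem~\ref{th:sharp} is not expected to be optimal.
\end{rem}

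\subsection{On the proofs}

As in \cite{CGG}, convergence to the diffusion on bounded intervals is standard, and the issue is to exchange the limits $\gD\searrow0$ and $n\to\infty$. In \cite{CGG} this is done by controlling the invariant probability of a Markov chain. No such chain is available here, because the best orbit in \eqref{eq:Sn} depends on the future. We prove instead that $\bbE S_n$ is almost additive, uniformly in $\gD$ (Proposition~\ref{th:unif}). The inputs are moment bounds on the tangent matrices and a concentration inequality (Lemma~\ref{th:conc}). The latter holds although we have no useful pathwise bound on the effect of a single $f_i$ on $S_n$.

Several ingredients have a history. The invariance under shears is the statistical tilt symmetry of \cite{SVBO}, and the comparison principle is the no passing rule of \cite{Middleton}. Building a supersolution whose slope is a random walk is an idea found in \cite{DJS}, and union bounds over discretized profiles are used in \cite{CDL,DS12}. Deducing a rate of convergence from concentration is classical in first passage percolation \cite{Alexander}. That a continuum of diffusive trajectories can advance linearly is known for isotropic Brownian flows \cite{CSS}.

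\section{Barriers and their growth rate: the proof of Proposition~\ref{th:rate}}
\label{sec:barriers}

An \emph{$F$-barrier} of length $n$ is a sequence $(w_0,\ldots,w_{n+1})$ such that
\begin{equation}\label{eq:barrier}
\nabla^2w_i+\gep f_i(w_i)+F\,\le\,0\,,\qquad\text{that is}\qquad p_i\,\le\,p_{i-1}-\gep f_i(w_i)-F\,,
\end{equation}
for $i=1,\ldots,n$. Its \emph{state} at step $i$ is $z_i:=(w_{i+1},p_i)$. We call $S^F_n(z)$ the supremum of $p_n-p_0$ over the $F$-barriers with $z_0=z$. For $F=0$ we just say barrier.

\begin{lemma}\label{th:orbit}
$S^0_n(a,b)=\max_{s\le b}p_n(a,s)-b$. In particular $S^0_n(0,0)=S_n$.
\end{lemma}

\begin{proof}
The maximum is attained because $p_n(a,\cdot)$ is continuous and $|p_n(a,s)-s|\le n\gep$. Take the orbit that starts from $(a,s)$, $s\le b$, and lower $w_0$ from $a-s$ to $a-b$. The result is a barrier with $z_0=(a,b)$, and this proves one inequality.

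Conversely, let $w$ be a barrier with $z_0=(a,b)$. Consider the sequences $(\tilde w_1,\ldots,\tilde w_{n+1})$ that lie below $w$, agree with $w$ at $1$ and at $n+1$, and satisfy \eqref{eq:barrier} with $F=0$ for $i=2,\ldots,n$. They form a nonempty compact set, since $\nabla^2\tilde w\le\gep$ provides a lower bound. Choose $\tilde w$ that minimizes $\sum_i\tilde w_i$. If the inequality were strict at some $i$, lowering $\tilde w_i$ slightly would preserve all the constraints. So equality holds for $i=2,\ldots,n$. Moreover $\tilde p_n\ge p_n$ and $s:=\tilde p_1+\gep f_1(a)\le p_1+\gep f_1(a)\le b$. Hence $\tilde w$ is the orbit that starts from $(a,s)$, and $p_n(a,s)\ge p_n$.
\end{proof}

By (H1), for every deterministic sequence $\psi$ the family $\{f_i(\cdot+\psi_i)\}_i$ has the same law as $\{f_i\}_i$. We refer to this as \emph{shear invariance}. Choose $\psi_i=a+(i-1)b-Fi(i-1)/2$. Then $w$ is an $F$-barrier with $z_0=(a,b)$ if and only if $w-\psi$ is a barrier for the shifted forces with $z_0=(0,0)$. Therefore, for every $z$ and $F$,
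\begin{equation}\label{eq:shear}
S^F_n(z)+nF\,\stackrel{\text{law}}=\,S_n\,,\qquad |S^F_n(z)+nF|\,\le\,n\gep\,.
\end{equation}
The same change of variables and Lemma~\ref{th:orbit} show that $S^F_n(z)$ is continuous in $z$ and that it is attained. We select an optimal barrier measurably by taking the largest maximizer $s$.

\begin{lemma}\label{th:splice}
Let $v$ and $w$ be $F$-barriers of length $n$ such that $v_1\le w_1$ and $v_j>w_j$ for some $j\in\{2,\ldots,n\}$. Then there is an $F$-barrier with the initial state of $v$ and the final state of $w$.
\end{lemma}

\begin{proof}
Take the smallest such $j$, and follow $v$ up to $j-1$ and $w$ from $j$ on. Only the sites $j-1$ and $j$ need to be checked. At $j-1$ the neighbor $v_j$ is replaced by the smaller value $w_j$. At $j$ the neighbor $w_{j-1}$ is replaced by $v_{j-1}\le w_{j-1}$. In both cases \eqref{eq:barrier} is preserved.
\end{proof}

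\begin{lemma}\label{th:conc}
For every $\gl\in\bbR$ we have $\bbE\exp(\gl(S_n-\bbE S_n))\le\exp(\gl^2\gep^2n/2)$.
\end{lemma}

\begin{proof}
Let $A_i\subset\bbR^2$ be the set of states $z_i$ that are reached by barriers with $z_0=(0,0)$. It depends only on $f_1,\ldots,f_i$. For a deterministic set $A$, let $\Psi_i(A)$ be the expectation of the supremum of $p_n$ over the sequences that satisfy $z_i\in A$ and \eqref{eq:barrier}, with $F=0$, at the sites $i+1,\ldots,n$. Then
\[
\bbE\left[S_n\,|\,f_1,\ldots,f_i\right]\,=\,\Psi_i(A_i)\,.
\]
The map $\Psi_i$ is increasing for inclusion. Shear invariance, with $\psi_j=r(j-i)$, gives $\Psi_i(A-(r,r))=\Psi_i(A)-r$.

Now fix $f_1,\ldots,f_{i-1}$ and consider two possible values $g$ and $\tilde g$ of $f_i$. Take a barrier of length $i$ for $g$ and lower $w_{i+1}$ by $2\gep$. Since $|g-\tilde g|\le2$, we obtain a barrier for $\tilde g$. Hence $A_i(\tilde g)\supset A_i(g)-(2\gep,2\gep)$, and
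\[
\Psi_i(A_i(\tilde g))\,\ge\,\Psi_i(A_i(g))-2\gep\,.
\]
So each increment of the Doob martingale of $S_n$ lies, given the past, in an interval of length $2\gep$. Hoeffding's lemma completes the proof.
\end{proof}

\noindent\emph{Proof of Proposition~\ref{th:rate}.}
Follow an optimal barrier for $n$ steps, and continue from its final state with an optimal barrier for the next $m$ forces. These forces are independent of that state, so \eqref{eq:shear} gives $\bbE S_{n+m}\ge\bbE S_n+\bbE S_m$. Hence $\bbE S_n/n$ converges to its supremum, which is at most $\gep$. Almost sure convergence follows from Lemma~\ref{th:conc} and the Borel-Cantelli lemma.

It remains to prove positivity. Along an orbit with deterministic initial state, $w_i$ depends only on $f_1,\ldots,f_{i-1}$. Therefore
\begin{equation}\label{eq:iid}
\text{the pairs }(\zeta_i,\xi_i):=(f_i(w_i),f_i'(w_i))\text{ are IID, with the law of }(f(0),f'(0))\,.
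\end{equation}
Both components are centered by (H1). In particular $\bbE p_n(0,0)=0$. The derivatives $y_i=\partial_sw_i$ and $J_i=\partial_sp_i$ at $(a,s)=(0,0)$ satisfy
\[
J_i=J_{i-1}-\gep\xi_iy_i\,,\qquad y_{i+1}=y_i+J_i\,,\qquad J_1=y_2=1\,.
\]
By (H3) there is $c>0$ with $\bbP(\xi_1>c)>0$. If $\xi_i>c$ and $J_i\ge0$ for all $i\le k$, then $y_i\ge1$ for $2\le i\le k$, and $J_k\le1-(k-1)\gep c$. This is impossible for $k$ large, so $\bbP(J_n<0)>0$ for some $n$. We always have $S_n\ge p_n(0,0)$, and the inequality is strict if $J_n<0$. Hence $\bbE S_n>0$.
\qed

\section{Pinning and depinning: the proof of Theorem~\ref{th:sharp}}

In this section $\gep$ is fixed and $F_c=F_c(\gep)$. We use the comparison principle for finite cooperative systems with Lipschitz coefficients: on a finite interval of sites, a subsolution and a supersolution of \eqref{eq:qew} stay ordered if they are ordered initially and, at all times, at the two boundary sites.

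\subsection{Below the threshold}
Item (1) is contained in the following estimate.

\begin{lemma}\label{th:pin}
If $F<F_c$ there exist $C,c>0$ such that $\bbP(\sup_tu_0(t)>h)\le C\exp(-c\sqrt h)$ for every $h>0$.
\end{lemma}

\begin{proof}
Choose $\ell$ with $\bbE S_\ell>\ell F$. Start from $w_0=w_1=h$ and build $w$ to the right, using an optimal $F$-barrier on each successive block of $\ell$ sites. By \eqref{eq:shear}, $\{p_{j\ell}\}_{j\ge0}$ is a random walk with bounded increments of law $S_\ell-\ell F$, hence with positive drift.

By \eqref{eq:barrier} the slope increases by at most $\gep+|F|$ in one step. So all the slopes in a block are larger than the last one, up to a constant. It follows that $p_i\ge-C(i+1)$ for all $i$. It also follows, by Hoeffding's inequality, that the last index $T$ with $p_T<1$ satisfies $\bbP(T\ge k)\le Ce^{-ck}$, uniformly in $h$. Therefore $w_i\to\infty$ and $\min_{i\ge0}w_i\ge h-C(T+1)^2$.

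Starting again from $w_0=w_1=h$, perform the mirror construction with the forces $f_0,f_{-1},\ldots$. We obtain a sequence that satisfies \eqref{eq:barrier} for all $i\in\bbZ$ and tends to $+\infty$ in both directions. It is nonnegative with probability at least $1-C\exp(-c\sqrt h)$. Since $u$ is bounded on bounded time intervals, on this event the comparison principle applies in all sufficiently large intervals of sites, and it gives $u_0(t)\le w_0=h$ for all $t$.
\end{proof}

The function $-u$ solves \eqref{eq:qew} with forces $-f_i(-\,\cdot)$, which satisfy (H1)-(H3), and with applied force $-F$. If $F>0$, then $-F$ is below the threshold of this reflected medium. So Lemma~\ref{th:pin}, translation invariance and the Borel-Cantelli lemma show that for $F>0$, almost surely,
\begin{equation}\label{eq:floor}
\inf_{t\ge0}u_{\pm n}(t)\,\ge\,-n\qquad\text{for all sufficiently large }n\,.
\end{equation}

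\subsection{Above the threshold}
Write $F=F_c+4\eta$ with $\eta\in(0,1/4]$. From now on the constants $C$ in this section depend only on $\gep$. The velocities of a configuration $w$ are
\[
V_i\,:=\,\nabla^2w_i+\gep f_i(w_i)+F\,.
\]
We show first that a slowly moving line must be strictly concave on large scales.

\begin{lemma}\label{th:slow}
There exist $\ell\in\bbN$ and $\Gamma\le C\eta^{-4}$ such that the following holds for every $n\in\ell\,\bbN$, outside an event of probability at most $Cn^6\exp(-\eta n/\sqrt\ell)$. Every $(w_0,\ldots,w_{n+1})$ with $|w_0|,|w_1|\le n^3$ and $V_1,\ldots,V_n\ge0$ satisfies
\begin{equation}\label{eq:slow}
p_n-p_0\,\le\,-\eta n+\Gamma\sum_{i=1}^nV_i\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell\ge2$, to be chosen, and $n=m\ell$. For $j=0,\ldots,m-1$, block $j$ consists of the sites $j\ell+1,\ldots,(j+1)\ell$. Let $U_j$ be the sum of the $V_i$ in block $j$, let $k_j:=\lfloor U_j\rfloor$, and let $y_j\in\bbZ^2$ be the componentwise integer part of $z_{j\ell}$.

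Since $p_i-p_{i-1}=V_i-\gep f_i(w_i)-F$, the slopes in block $j$ differ from $p_{j\ell}$ by at most $C\ell+U_j$. Hence $y_{j+1}$ belongs to a deterministic set, which depends on $(y_j,k_j)$ and has at most $C\ell^3(1+k_j)^2$ elements. There are at most $Cn^6$ possible values of $y_0$. We call \emph{skeleton} any sequence $(y_j,k_j)_{j<m}$ that is compatible with these restrictions.

Set $F':=F-\eta$ and $K:=2+2\gep$. For $y\in\bbZ^2$ define
\[
Z_j(y)\,:=\,S^{F'}_\ell\big(y+(0,K)\big)+\ell F'\,,
\]
computed with the forces of block $j$. By \eqref{eq:shear}, $Z_j(y)$ has the law of $S_\ell$ and $Z_j(y)\ge-\gep\ell$. We claim that, with $\Gamma:=2+2\gep\ell/\eta$,
\begin{equation}\label{eq:block}
p_{(j+1)\ell}-p_{j\ell}\,\le\,K-\ell F'+Z_j(y_j)-k_j+\Gamma U_j\,.
\end{equation}

If $U_j\le\eta$, then $k_j=0$ and $w$ is an $F'$-barrier in block $j$. Let $v$ be the sequence that starts from the state $y_j+(0,K)$ and satisfies \eqref{eq:barrier} with force $F'$ and with equality. Then
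\[
v_{j\ell+1}\le w_{j\ell+1}\,,\qquad v_{j\ell+2}-w_{j\ell+2}\,>\,K-2-2\gep\,=\,0\,.
\]
Lemma~\ref{th:splice} gives $p_{(j+1)\ell}\le p_{j\ell}+K+Z_j(y_j)-\ell F'$, so \eqref{eq:block} holds. If instead $U_j>\eta$, then
\[
p_{(j+1)\ell}-p_{j\ell}\,\le\,U_j+\gep\ell-\ell F\,\le\,U_j+2\gep\ell+Z_j(y_j)-\ell F'\,.
\]
This implies \eqref{eq:block}, because $2\gep\ell\le2\gep\ell U_j/\eta$ and $k_j\le U_j$.

Choose now $\gl=\ell^{-1/2}$. Lemma~\ref{th:conc} and $\bbE S_\ell\le\ell F_c$ give $\bbE e^{\gl Z_j(y)}\le Ce^{\gl\ell F_c}$, and we have $\sum_{k\ge0}(1+k)^2e^{-\gl k}\le C\ell^{3/2}$. Different blocks are independent, so
\[
\sum_{\text{skeletons}}\bbE\exp\Big(\gl\sum_{j<m}\big(K+Z_j(y_j)-k_j\big)\Big)\,\le\,Cn^6\big(C\ell^{9/2}e^{\gl\ell F_c}\big)^m\,\le\,Cn^6e^{\gl(F_c+\eta)n}\,.
\]
The last step holds if $\sqrt\ell\,\log(C\ell^{9/2})\le\eta\ell$, which is true for $\ell=\lceil C_1\eta^{-3}\rceil$ with $C_1$ large. This choice gives $\Gamma\le C\eta^{-4}$.

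By Markov's inequality, outside an event of probability at most $Cn^6e^{-\gl\eta n}$ every skeleton satisfies $\sum_j(K+Z_j(y_j)-k_j)\le(F_c+2\eta)n$. Summing \eqref{eq:block} over $j$ and using $F'=F_c+3\eta$, we obtain \eqref{eq:slow}.
\end{proof}

\noindent\emph{Proof of item (2).}
Assume first that $F=F_c+4\eta$ with $\eta\le1/4$. For $n\in\ell\,\bbN$, let $v(t)$ solve the equation in \eqref{eq:qew} for $|i|<n$, with
\[
v_{\pm n}(t)=-n\,,\qquad v_i(0)=-n-\frac\gep2(n^2-i^2)\,.
\]
By \eqref{eq:floor} and comparison, almost surely $u\ge v$ for all large $n$.

The velocities $V_i=\dot v_i$ are positive at time zero, since $\nabla^2v_i(0)=\gep$. They solve $\dot V_i=\nabla^2V_i+\gep f_i'(v_i)V_i$ with zero boundary values, so they remain nonnegative. On the other hand $v$ stays below the stationary supersolution $-n+\frac12(\gep+F)(n^2-i^2)$. Hence $|v_i(t)|\le n^3$ for $n$ large, and
\[
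\int_0^\infty\sum_{|i|<n}V_i(t)\dd t\,\le\,(2\gep+F)n^3\,.
\]
Consequently there is a time $t\le t_n:=2(2\gep+F)\Gamma n^2/\eta$ at which $\sum_{|i|<n}V_i\le\eta n/(2\Gamma)$.

By the Borel-Cantelli lemma, almost surely and for all large $n$, the conclusion of Lemma~\ref{th:slow} holds in each of the $n$ intervals of sites $\{j-n+1,\ldots,j\}$, $j=0,\ldots,n-1$. Applying it to $v(t)$ we get
\[
v_n(t)+v_{-n}(t)-2v_0(t)\,=\,\sum_{j=0}^{n-1}(p_j-p_{j-n})\,\le\,-\frac{\eta n^2}2\,.
\]
Since $v_0$ is nondecreasing, $u_0(t)\ge\eta n^2/4-n$ for all $t\ge t_n$. Given $t$, choose the largest $n\in\ell\,\bbN$ with $t_n\le t$. This yields
\[
\liminf_{t\to\infty}\frac{u_0(t)}t\,\ge\,\frac{\eta^2}{8(2\gep+F)\Gamma}\,\ge\,\frac{\eta^6}C\,.
\]
If $F>F_c+1$, the function $v$ built for the force $F_c+1$ is a subsolution and the same argument applies. The proof of Theorem~\ref{th:sharp} is complete.
\qed

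\section{Scaling limit of the random maps: the proof of Theorem~\ref{th:LO}}

We now use the variables of \eqref{eq:mapD}, with $\gD\le1$. States are pairs $z_i=(w_{i+1},P_i)$, and $P_n(s)$ is the slope at step $n$ of the orbit that starts from $(0,s)$. We set $\sS_n:=S_n/\gD=\max_{s\le0}P_n(s)$. Proposition~\ref{th:rate} and Lemma~\ref{th:conc} become
\begin{equation}\label{eq:scaled}
\frac{F_c(\gep)}{\gep^{4/3}}\,=\,\lim_{n\to\infty}\frac{\bbE\sS_n}{n\gD}\,=\,\sup_n\frac{\bbE\sS_n}{n\gD}\,,\qquad\quad
\bbE e^{\gl(\sS_n-\bbE\sS_n)}\,\le\,e^{\gl^2n\gD/2}\,.
\end{equation}
Let $N:=\lceil1/\gD\rceil$, so that $1\le N\gD\le2$. In this section all constants are independent of $\gD$.

\subsection{Estimates from the tangent matrices}
Along an orbit with deterministic initial state we have $P_n-P_0=-\sqrt\gD\sum_{i\le n}\zeta_i$ and $\partial z_n/\partial z_0=M_n\cdots M_1$, where
\begin{equation}\label{eq:M}
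M_i\,=\,\begin{pmatrix}1-\gD^{3/2}\xi_i&\gD\\-\sqrt\gD\,\xi_i&1\end{pmatrix}\,.
\end{equation}
By \eqref{eq:iid} these matrices are IID. For a unit vector $e=(e_1,e_2)$ and an even integer $q$ we have $|M_ie|^q=1-q\sqrt\gD\,\xi_ie_1e_2+O(\gD)$, uniformly. Since $\bbE\xi_i=0$, iteration gives
\begin{equation}\label{eq:mom}
\bbE\Vert M_n\cdots M_1\Vert^q\,\le\,C_q\exp(C_qn\gD)\,.
\end{equation}

\begin{lemma}\label{th:apriori}
We have $\bbE e^{\sS_n}\le Ce^{Cn\gD}$. Moreover, for every $K>0$,
\begin{equation}\label{eq:loc}
\bbP\Big(\sS_n\ne\max_{-K\le s\le0}P_n(s)\Big)\,\le\,Ce^{Cn\gD-K/2}+\frac{4n\gD}{K^2}\,.
\end{equation}
\end{lemma}

\begin{proof}
Since $P_n(s)\to-\infty$ as $s\to-\infty$, the fundamental theorem of calculus gives
\begin{equation}\label{eq:ftc}
e^{\sS_n}\,\le\,\int_{-\infty}^0e^{P_n(s)}\,|\partial_sP_n(s)|\dd s\,.
\end{equation}
By Hoeffding's lemma $\bbE e^{2P_n(s)}\le e^{2s+2n\gD}$. The first claim follows from the Cauchy-Schwarz inequality and \eqref{eq:mom}.

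By Lemma~\ref{th:orbit} and \eqref{eq:shear}, $\max_{s\le-K}P_n(s)$ has the law of $\sS_n-K$. So it is at least $-K/2$ with probability at most $Ce^{Cn\gD-K/2}$. Finally $\bbP(P_n(0)\le-K/2)\le4n\gD/K^2$ by Chebyshev's inequality. Outside these two events the maximum is attained in $[-K,0]$.
\end{proof}

For $z_0=(a,b)$, let $D(z_0):=z_N-(a+N\gD b,b)$ be the deviation of the orbit from free flight after $N$ steps.

\begin{lemma}\label{th:cell}
For every closed unit square $Q\subset\bbR^2$ we have $\bbE\sup_Q|D|^{16}\le C$.
\end{lemma}

\begin{proof}
The components of $D(z_0)$ are $\gD\sum_{i\le N}(P_i-P_0)$ and $P_N-P_0$. So $\bbE|D(z_0)|^{16}\le C$, by the random walk representation of the slopes. By \eqref{eq:mom} also $\bbE\Vert\nabla D(z_0)\Vert^{16}\le C$. Both bounds are uniform in $z_0$. We conclude by Morrey's inequality $\sup_Q|D|\le C\Vert D\Vert_{W^{1,16}(Q)}$.
\end{proof}

\subsection{A finite size estimate that is uniform in $\gD$}

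\begin{proposition}\label{th:unif}
There exist $C$ and $L_0$ such that for every $\gD\le1$ and every integer $L\ge L_0$, with $n=LN$,
\begin{equation}\label{eq:unif}
\frac{F_c(\gep)}{\gep^{4/3}}\,\le\,\frac{\bbE\sS_n}{n\gD}+C\sqrt{\frac{\log L}L}\,.
\end{equation}
\end{proposition}

\begin{proof}
It suffices to prove that for $L\ge L_0$
\begin{equation}\label{eq:double}
\bbE\sS_{2n}\,\le\,2\,\bbE\sS_n+C\sqrt{L\log L}\,.
\end{equation}
Indeed, apply \eqref{eq:double} with $2^kL$ in place of $L$, divide by $2^{k+1}n\gD\ge2^{k+1}L$, and sum over $k\ge0$. By \eqref{eq:scaled} the result is \eqref{eq:unif}.

Divide the sites $1,\ldots,2n$ into $2L$ blocks of length $N$, and set $\mathcal B:=[-L^3,L^3]^2$. Let $\sS_n'(z)$ be the largest increase of the rescaled slope over the barriers on the sites $n+1,\ldots,2n$ that start from the state $z$. It has the law of $\sS_n$. Consider the following events.
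\smallskip
\begin{enumerate}
\item The maximum that defines $\sS_{2n}$ is attained at some $s^*\in[-L^{3/2},0]$.
\item In each block, every orbit that enters the block in a state of $\mathcal B$ deviates from free flight by at most $\sqrt L$ at the end of the block.
\item The variables $\sS_n$, $\sS_{2n}$ and $\sS'_n(z)$, $z\in\mathcal B\cap\bbZ^2$, are all within $C_2\sqrt{L\log L}$ of their expectations.
\end{enumerate}
\smallskip
The probability of each event tends to one as $L\to\infty$, uniformly in $\gD$. For (1) this is \eqref{eq:loc}. For (2), Lemma~\ref{th:cell} and a union bound over $2L$ blocks and $4L^6$ squares bound the probability of failure by $CL^7L^{-8}$. For (3) it follows from \eqref{eq:scaled} and a union bound, if $C_2$ is large. So for $L\ge L_0$ we can fix a medium for which the three events occur.

Let $w$ be the orbit that starts from $(0,s^*)$. By (2) and induction over the blocks, its states at the ends of the blocks have slope at most $3L^{3/2}$ and position at most $14L^{5/2}$ in absolute value. In particular they lie in $\mathcal B$, if $L_0$ is large. Let $(a,b)$ be its state at step $n$, and note that $b\le\sS_n$. Set
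\[
K:=\lceil5\sqrt L\,\rceil\,,\qquad z':=\big(\lfloor a\rfloor,\lceil b\rceil+K\big)\in\mathcal B\cap\bbZ^2\,,
\]
and let $v$ be the orbit that has state $z'$ at step $n$. Then $v_{n+1}\le w_{n+1}$, while (2) gives
\[
v_{n+N+1}-w_{n+N+1}\,\ge\,-1+N\gD K-2\sqrt L\,>\,0\,.
\]
By Lemma~\ref{th:splice} there is a barrier on the sites $n+1,\ldots,2n$ that starts from $z'$ and ends with the slope of $w$, which is $\sS_{2n}$. Therefore
\[
\sS_{2n}\,\le\,\lceil b\rceil+K+\sS_n'(z')\,\le\,\sS_n+1+K+\sS_n'(z')\,.
\]
Together with (3), this proves \eqref{eq:double}.
\end{proof}

\subsection{The diffusion limit}

\begin{lemma}\label{th:conv}
Fix $L\in\bbN$ and let $n=LN$. Then $\cS_L$ is integrable and $\lim_{\gD\searrow0}\bbE\sS_n=\bbE\cS_L$.
\end{lemma}

\begin{proof}
Fix $s_1,\ldots,s_k$. The orbits that start from $(0,s_1),\ldots,(0,s_k)$ form a Markov chain in $\bbR^{2k}$, with coordinates $(w^\alpha,P^\alpha)$, $\alpha=1,\ldots,k$. Locally uniformly in the state, its increments have the following properties.
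\smallskip
\begin{itemize}
\item They are $O(\sqrt\gD)$.
\item Their mean, divided by $\gD$, is $P^\alpha$ for $w^\alpha$ and zero for $P^\alpha$.
\item Their second moments, divided by $\gD$, equal $R(w^\alpha-w^\beta)$ for the pair $(P^\alpha,P^\beta)$, and they tend to zero for all the other pairs.
\end{itemize}
\smallskip
The limits are the coefficients of the $k$-point motion of \eqref{eq:sde}. Its martingale problem is well posed: the drift is linear, and the diffusion matrix has bounded second derivatives, hence a Lipschitz square root \cite[Th.~5.2.3]{SV}. By the diffusion approximation theorem \cite[Th.~11.2.3]{SV}, and since $n\gD\to L$, the finite dimensional laws of $P_n(\cdot)$ converge to those of $\cP(L;\cdot)$.

By \eqref{eq:mom} we have $\bbE|P_n(s)-P_n(s')|^2\le C_L|s-s'|^2$. Kolmogorov's criterion then yields convergence in law in $C([-K,0])$ for every $K$, so the maxima over $[-K,0]$ converge in law. Lemma~\ref{th:apriori}, Fatou's lemma and monotone convergence give $\bbE e^{\cS_L}<\infty$. The bound \eqref{eq:loc} is uniform in $\gD$ and vanishes as $K\to\infty$, so $\sS_n$ converges in law to $\cS_L$.

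Finally $\{\sS_n\}$ is uniformly integrable, because $\bbE e^{\sS_n}\le C_L$ and $\sS_n\ge P_n(0)$, which is bounded in $L^2$. This proves the lemma.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{th:LO}.}
Let $\gD\searrow0$ in \eqref{eq:scaled} and in \eqref{eq:unif}, with $L$ fixed. By Lemma~\ref{th:conv},
\[
\frac{\bbE\cS_L}L\,\le\,\liminf_{\gep\searrow0}\frac{F_c(\gep)}{\gep^{4/3}}\,\le\,\limsup_{\gep\searrow0}\frac{F_c(\gep)}{\gep^{4/3}}\,\le\,\frac{\bbE\cS_L}L+C\sqrt{\frac{\log L}L}\,.
\]
The first inequality holds for every $L$ and the last one for $L\ge L_0$. All the claims follow by letting $L\to\infty$.
\qed

\section{Lyapunov exponent and pinning constant: the proof of Proposition~\ref{th:kappa}}

Fix $s$, and let $(Y,J)$ be the derivative in $s$ of the solution of \eqref{eq:sde} that starts from $(0,s)$. It solves the linearized system
\[
\dd Y=J\dd x\,,\qquad\dd J=-Y\sum_k\phi_k'(W)\dd B_k\,,\qquad(Y(0),J(0))=(0,1)\,.
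\]
We have $\Vert\phi\Vert^2=R(0)$, $\Vert\phi'\Vert^2=\gs^2$ and $\langle\phi,\phi'\rangle=0$. By L\'evy's characterization,
\[
B:=\frac1\gs\sum_k\int_0^\cdot\phi_k'(W)\dd B_k\qquad\text{and}\qquad\frac{\cP(\cdot\,;s)-s}{\sqrt{R(0)}}
\]
are independent standard Brownian motions. Thus $(Y,J)$ solves \eqref{eq:lin}, and it is independent of $\cP(\cdot\,;s)$.

\medskip

We start with the lower bound. Integration by parts turns \eqref{eq:lin} into
\[
Y(x)=\int_0^xJ(y)\dd y\,,\qquad J(x)=1-\gs B(x)Y(x)+\gs\int_0^xB(y)J(y)\dd y\,.
\]
By Gronwall's lemma, $J(1)$ is a continuous function of the path $B\in C([0,1])$. For the path $\gs B(x)=\pi^2x$ the solution is $J(x)=\cos(\pi x)$, so $J(1)=-1$. The Wiener measure charges every neighborhood of this path, hence $\bbP(J(1)<0)>0$.

Take $s=0$. We always have $\cS_1\ge\cP(1;0)$, and the inequality is strict when $J(1)<0$. Therefore, by Theorem~\ref{th:LO},
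\[
\kappa\,\ge\,\bbE\cS_1\,>\,\bbE\cP(1;0)\,=\,0\,.
\]

\medskip

We turn to the upper bounds. As $s\to-\infty$, $\cP(L;s)$ tends to $-\infty$ in probability, hence almost surely along a sequence. So, as in \eqref{eq:ftc}, for every $\gl>0$
\[
e^{\gl\cS_L}\,\le\,\gl\int_{-\infty}^0e^{\gl\cP(L;s)}\,|\partial_s\cP(L;s)|\dd s\,.
\]
Jensen's inequality and the independence noted above give
\[
e^{\gl\bbE\cS_L}\,\le\,\bbE e^{\gl\cS_L}\,\le\,e^{\gl^2R(0)L/2}\,\bbE|J(L)|\,.
\]
Hence $\kappa\le\gl R(0)/2+\cL_1/\gl$. Here $\cL_1\ge0$, because $\bbE J(L)=1$, and optimizing over $\gl$ yields $\kappa\le\sqrt{2R(0)\cL_1}$.

Finally, by It\^o's formula the second moments of \eqref{eq:lin} solve
\[
\big(\bbE Y^2\big)'=2\,\bbE[YJ]\,,\qquad\big(\bbE[YJ]\big)'=\bbE J^2\,,\qquad\big(\bbE J^2\big)'=\gs^2\,\bbE Y^2\,.
\]
The eigenvalues of this linear system are the cube roots of $2\gs^2$. By the Cauchy-Schwarz inequality $\cL_1\le(2\gs^2)^{1/3}/2$, which is the last bound in \eqref{eq:kappa}. This completes the proof of Proposition~\ref{th:kappa}.
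\qed

\end{document}
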